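\documentclass{amsart}
\usepackage[letterpaper, margin=1.3in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\avg}{avg}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
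\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}

\begin{document}

\title[Sharpness of Tai's dimension count]{Sharpness of Tai's dimension count for the slope of Siegel cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the second term in the large genus asymptotics of the slope $s_g$ of the moduli space of principally polarized abelian varieties: $4\pi^2e/s_g=g+\frac12\log g+o(\log g)$. Equivalently, Tai's count of the conditions for vanishing at the boundary is sharp up to a factor $g^{o(1)}$. The proof tests a cusp form on Nevanlinna--Pick disks that pass through many cusps at once, averaged over tuples of vectors in a random symplectic lattice.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

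Let $\cA_g$ be the moduli space of principally polarized complex abelian varieties of dimension $g$. A nonzero Siegel cusp form $f$ of weight $k$ vanishes to some order $\ord(f)>0$ along the boundary divisor of Mumford's partial compactification. The \emph{slope} of $\cA_g$ is
$$
s_g\coloneqq\inf_f\frac{k}{\ord(f)}.
$$
It determines the cone of pseudo-effective divisors. Since the canonical class has slope $g+1$, it plays a central role in the birational geometry of $\cA_g$. It also measures how many Fourier--Jacobi coefficients are needed to determine a modular form. For $g\le5$ its values are $12,10,9,8,\frac{54}{7}$; see \cite{FGSV14}. Finding $s_g$ in general is \cite[Open Problem 4]{Gru09}; see also \cite[Section 4]{CFM13}.

For large $g$, forms of small slope come from a dimension count due to Tai. He compared the number of linear conditions in the requirement $\ord(f)\ge bk$ with the dimension of the space of forms of weight $k$. As $k\to\infty$, the leading terms of his two counts have ratio
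$$
\mu_g(b)\coloneqq\frac{(4\pi^2b)^g}{2\zeta(2g)\,g!},
$$
and there are solutions when $\mu_g(b)<1$. In other words (\cite{Tai82}, \cite[Theorem 5.19]{Gru09}),
\begin{equation}\label{eqn:Tai}
s_g\le\frac{4\pi^2}{(2\zeta(2g)\,g!)^{1/g}},\qquad\text{that is,}\qquad \mu_g(1/s_g)\ge1.
\end{equation}

Lower bounds for $s_g$ go back to Siegel's use of the maximum principle. Eichler \cite{Eic75} proved $s_g\ge2\sqrt3\,\pi/\gamma_g^2$, where $\gamma_g$ is Hermite's constant, and Poor--Yuen \cite{PY06} replaced $\gamma_g$ by the Berg\'e--Martinet constant. These bounds have order $g^{-2}$. Recently Bakker--Grushevsky \cite{BG26} determined the order of the slope of the moduli space of curves, using analytic test curves for the lower bound, and they also improved the classical lower bounds for $s_g$.

This paper addresses the question of how much is lost in Tai's count. A form could vanish to an order at which there are far more conditions than unknowns. We show that the conditions can outnumber the unknowns by at most a factor $g^{o(1)}$.

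\subsection{Main result}

\begin{theorem}[={\bf Theorem \ref{thm:Final}}]\label{thm:Main}
For every $\delta>0$ and all sufficiently large $g$, we have
$$
1\le\mu_g(1/s_g)\le g^{\delta}.
$$
Consequently, as $g\to\infty$,
$$
\frac{4\pi^2e}{s_g}=g+\frac12\log g+o(\log g).
$$
\end{theorem}

The first inequality is \eqref{eqn:Tai}. Our contribution is the second.

\subsection{Remarks on the statement}

\subsubsection{The order of precision}
The function $\mu_g$ is homogeneous of degree $g$. The leading asymptotics $s_g\sim4\pi^2e/g$ therefore says only that $\mu_g(1/s_g)=e^{o(g)}$. Even a polynomial bound on $\mu_g(1/s_g)$ leaves the coefficient of $\log g$ undetermined. To our knowledge, no earlier lower bound for $s_g$ matches \eqref{eqn:Tai} to second order.

\subsubsection{Comparison with sphere packings}
Following a shortest lattice vector from a maximum of the Petersson norm gives $4\pi/s_g\le\gamma_{2g}$ (see Remark \ref{rem:Pointwise}). By Klartag's theorem \cite{Kla25}, $\mu_g(\gamma_{2g}/4\pi)$ is at least a constant multiple of $g^2$. So Theorem \ref{thm:Main} would not follow from this inequality even if Hermite's constant were known exactly.

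\subsubsection{Other types of forms}
By a norm argument of Bruinier--Westerholt-Raum \cite{BWR15}, the bound $\ord(f)\le k/s_g$ also holds for forms of integral or half-integral weight with values in a representation of the metaplectic group with finite image. Theorem \ref{thm:Main} thus gives a vanishing criterion for all such forms.

\subsection{Remarks on the proof}

Let $u$ be the logarithm of the Petersson norm of $f$, divided by $k$. A point of $\cA_g$ is a symplectic lattice \cite{BS94}, and each primitive vector of the lattice points to a cusp where $f$ vanishes. Jensen's inequality on a disk through this cusp bounds $\ord(f)/k$ by the squared length of the vector, up to boundary values of $u$. The boundary values cancel on average if the vectors used are numerous enough. We can guarantee this only when a random lattice has polynomially many of them, so single vectors lose a power of $g$ in $\mu_g$.

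We remove this loss by using disks through $n+1$ cusps. One vector, the root, gets weight $1$, and the other $n$ get weight $n^{-1/2}$. The root is not symplectically orthogonal to the others. As a result, each light vector is charged essentially only for its component orthogonal to the root. Each light vector can then be long enough to be numerous, while its orthogonal component has the length predicted by Tai's count. Only the root is too long, and its share of the total weight tends to $0$ as $n\to\infty$.

Several tools are classical. The disks are given by the $J$-inner matrix functions of boundary Nevanlinna--Pick interpolation \cite{Pot55,BGR90}. The averaging rests on the mean value theorem of Siegel and Weil \cite{Sie45,Wei82} and on a second moment estimate in the manner of Rogers \cite{Rog55}. For single vectors in symplectic lattices, second moments were computed by Kelmer--Yu \cite{KY21} and Holm--Kim \cite{HK26}; we need a version for tuples. To bound the variance of $u$ we use Oh's quantitative form of property (T) \cite{Oh02}.

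\subsection{Future work}
We do not know whether $\mu_g(1/s_g)$ is bounded. Our proof fixes $n$ before letting $g\to\infty$, so it gives no rate for the term $o(\log g)$ and no new value of $s_g$ in small genus. A rate would require estimates that are uniform in $n$.

\subsection{Outline of the paper}
Section \ref{sect:Setup} fixes notation and records the decay of a form at the cusps. Section \ref{sect:Variance} bounds the variance of $u$. Section \ref{sect:Tuples} gives a criterion for averages over tuples of lattice vectors to equidistribute. Section \ref{sect:Disks} constructs the disks. Section \ref{sect:Proof} verifies the criterion along their boundaries and proves Theorem \ref{thm:Main}.

\section{Siegel modular forms and symplectic lattices}\label{sect:Setup}
In this section, we describe modular forms and lattice vectors in terms of Lagrangian frames. We write $\ii=\sqrt{-1}$.

\subsection{Frames}
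Let $J=\left(\begin{smallmatrix}0&-I\\ I&0\end{smallmatrix}\right)$, $G=\Sp_{2g}(\bR)$ and $\Gamma=\Sp_{2g}(\bZ)$. Then $\cA_g=\Gamma\backslash\bH_g$, where $\bH_g=G/U(g)$ is the Siegel upper half-space. We denote by $\bE$ the integral against the invariant probability measure on $\cA_g$ or on $\Gamma\backslash G$.

A \emph{frame} is a complex $2g\times g$ matrix $Z=\binom{Z_1}{Z_2}$ such that
$$
Z^TJZ=0,\qquad Y(Z)\coloneqq\frac1{2\ii}Z^*JZ>0.
$$
It represents the point $\tau=Z_1Z_2^{-1}\in\bH_g$. For $Z=\binom\tau I$ we have $Y(Z)=\Im\tau$.

Fix a nonzero cusp form $f$ of weight $k$ for $\Gamma$. Its order $\ord(f)$ is its order of vanishing in the variable $e^{2\pi\ii\tau_{11}}$. Put $\tilde f(Z)=\det(Z_2)^{-k}f(Z_1Z_2^{-1})$, which is holomorphic in $Z$, and
\begin{equation}\label{eqn:u}
u(Z)\coloneqq\frac1k\log|\tilde f(Z)|+\frac12\log\det Y(Z).
\end{equation}
This is a function $\cA_g\to[-\infty,\infty)$. It is bounded above because $f$ is a cusp form.

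\begin{convention}
The symbols $O$ and $o$ refer to $g\to\infty$, and $g$ is always assumed large. They may depend on parameters declared to be fixed, such as the number of vectors in a tuple. They never depend on $f$.
\end{convention}

\subsection{Gram matrices}
We measure squared lengths in units of
$$
m\coloneqq\frac{(g!)^{1/g}}{\pi},
$$
the squared radius of the ball of volume $1$ in $\bR^{2g}$. For a real $2g\times d$ matrix $V$, regarded as a $d$-tuple of vectors, define
$$
A(V)\coloneqq\frac1mV^TJV,\qquad H_Z(V)\coloneqq\frac1m(V^TJZ)\,Y(Z)^{-1}(V^TJZ)^*.
$$
The Hermitian matrix $H_Z(V)$ depends on $Z$ only through $\tau$, and $H_{\gamma Z}(\gamma V)=H_Z(V)$ for $\gamma\in G$. At $\tau=\ii I$, the matrix $mH_\tau(V)$ is the usual Hermitian Gram matrix of $V$ in $\bR^{2g}=\bC^g$. Hence, for every $\tau$, we have $\Im H_\tau(V)=-A(V)$, and $\Re H_\tau$ is a Euclidean inner product on $\bR^{2g}$.

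An integer matrix is \emph{primitive} if its columns can be extended to a $\bZ$-basis.

\begin{lemma}\label{lem:Cusp}
Let $0<\lambda<\frac{4\pi\ord(f)}{mk}$. There is a constant $C_{f,\lambda}$ such that
$$
u(Z)\le C_{f,\lambda}-\frac{\lambda}{2H_Z(v)}
$$
for every frame $Z$ and every primitive $v\in\bZ^{2g}$.
\end{lemma}

\begin{proof}
The group $\Gamma$ is transitive on primitive vectors, so we may assume that $v$ is the first basis vector. Then $y\coloneqq1/(mH_Z(v))$ equals $1/((\Im\tau)^{-1})_{11}$. Fix all entries of $\tau$ except $\tau_{11}$. Then $y-\Im\tau_{11}$ and $\det(\Im\tau)/y$ are constant. With $\beta=\ord(f)/k$ and $q=e^{2\pi\ii\tau_{11}}$, we get
$$
u-\tfrac12\log y+2\pi\beta y=\tfrac1k\log|q^{-\ord(f)}f|+\text{constant}.
$$
The function $q^{-\ord(f)}f$ is holomorphic at $q=0$. By the maximum principle, the left-hand side is at most $\sup u+2\pi\beta$ for $y\ge1$. For $y\le1$ we use $u\le\sup u$. The lemma follows since $m\lambda/2<2\pi\beta$.
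\end{proof}

\section{Variance of the logarithmic norm}\label{sect:Variance}
In this section, we show that the variance of $u$ on $\cA_g$ is bounded independently of $f$ and $g$.

\subsection{Decay of correlations}
Let $\Xi(t)$ be the Harish-Chandra function of $\mathrm{SL}_2(\bR)$ evaluated at $\diag(e^t,e^{-t})$. It satisfies $\Xi(0)=1$ and $0<\Xi(t)<1$ for $t>0$. We use the following case of Oh's theorem, for the strongly orthogonal system formed by the positive long roots.

\begin{theorem}[{\cite[Theorem 1.1]{Oh02}}]\label{thm:Oh}
Let $g\ge2$, and let $x,y$ be $U(g)$-fixed vectors in a unitary representation of $G$ without nonzero invariant vectors. For $t_1\ge\dots\ge t_g\ge0$ and $\gamma=\diag(e^{t_1},\dots,e^{t_g},e^{-t_1},\dots,e^{-t_g})$, we have
$$
|\langle\gamma x,y\rangle|\le\Xi(t_1)\cdots\Xi(t_g)\,\|x\|\,\|y\|.
$$
\end{theorem}

\subsection{The variance bound}

\begin{lemma}\label{lem:Harnack}
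There is an absolute constant $C_0\ge1$ such that every nonnegative superharmonic function $p$ on $\{|z|<\frac12\}$ satisfies
$$
\avg_{|z|=1/4}p(z)^2\le C_0^2\,p(0)\,p(\tfrac14).
$$
\end{lemma}

\begin{proof}
It suffices to bound the $L^2$-norm of $p$ on the circle $|z|=\frac14$ by $C_0\,p(z_0)$ for every $|z_0|\le\frac14$. By the Riesz and Herglotz representations, $p$ is a positive superposition of Green kernels and Poisson kernels. By Minkowski's inequality, it suffices to treat a single kernel. If its pole has modulus at least $\frac38$, use Harnack's inequality. Otherwise its $L^2$-norm on the circle is bounded above, and its minimum on $|z_0|\le\frac14$ is bounded below, by positive absolute constants.
\end{proof}

\begin{proposition}\label{prop:Variance}
We have $u\in L^2(\cA_g)$ and $\bE(u-\bE u)^2=O(1)$.
\end{proposition}

\begin{proof}
Let $\theta=1/(4C_0^2)$. Choose an absolute constant $\ell\in\bZ_{>0}$ such that $\Xi(t)^\ell\le\theta/2$ when $\tanh t\in\{\frac14,\frac34\}$, and assume $g\ge\max(\ell,2)$. For $|z|<1$, put
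$$
\iota(z)=\diag\Big(\ii\tfrac{1+z}{1-z}I_\ell,\ \ii I_{g-\ell}\Big)\in\bH_g.
$$

Choose $u_0\in\bR$ such that $\{u<u_0\}$ has measure at most $\theta$ and $\{u>u_0\}$ has measure at most $1-\theta$. For $N>0$ let $F=\max(u-u_0,-N)$, a bounded continuous function. Let $F^\pm$ be its positive and negative parts and $\alpha_\pm=\|F^\pm\|_2$. For a random $\gamma\in\Gamma\backslash G$, write $F_z=F(\gamma\,\iota(z))$. Each $F_z$ has the same law as $F$. The Cauchy--Schwarz inequality gives $(\bE F^+)^2\le(1-\theta)\alpha_+^2$ and $(\bE F^-)^2\le\theta\alpha_-^2$. Applying Theorem \ref{thm:Oh} to $F^\pm-\bE F^\pm$, we obtain
\begin{equation}\label{eqn:Correlation}
\bE[F_0^+F_z^+]\le(1-\tfrac\theta2)\alpha_+^2,\qquad\bE[F_0^-F_z^-]\le\tfrac{3\theta}2\alpha_-^2,\qquad |z|\in\{\tfrac14,\tfrac34\}.
\end{equation}

By \eqref{eqn:u}, the function $h(z)=F_z-\frac\ell2\log(1-|z|^2)$ is a maximum of two subharmonic functions, so it is subharmonic. On $|z|\le\frac34$ we have $F_z\le h(z)\le F_z+\ell$. Set
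$$
Q=\ell+\avg_{|z|=3/4}F_z^+.
$$
The Poisson inequality gives $h(0)\le Q$, and $h\le5Q$ on $|z|\le\frac12$.

In particular $F_0^+\le Q$. By \eqref{eqn:Correlation},
$$
\alpha_+^2\le\bE[F_0^+Q]\le\ell\alpha_++(1-\tfrac\theta2)\alpha_+^2.
$$
Thus $\alpha_+\le2\ell/\theta$ and $\|Q\|_2=O(1)$.

On $|z|<\frac12$, the superharmonic function $p=5Q-h$ satisfies $F_z^-\le p(z)\le5Q+F_z^-$. Lemma \ref{lem:Harnack} and \eqref{eqn:Correlation} give
$$
\alpha_-^2\le C_0^2\,\bE\big[(5Q+F_0^-)(5Q+F^-_{1/4})\big]\le C_0^2\big(25\|Q\|_2^2+10\|Q\|_2\,\alpha_-\big)+\tfrac38\alpha_-^2.
$$
Hence $\alpha_-=O(1)$. Both bounds are independent of $N$, and letting $N\to\infty$ gives $\|u-u_0\|_2=O(1)$.
\end{proof}

\section{Tuples of lattice vectors}\label{sect:Tuples}
In this section, we average $u$ over lattices that contain a tuple with a prescribed Gram matrix. We give a criterion for such averages to be close to $\bE u$ (Proposition \ref{prop:Equi}). The size $d$ of the tuples is fixed.

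\subsection{The mean value formula}
Let $\cH_d$ be the set of positive definite Hermitian $d\times d$ matrices $H$ such that $m\Im H$ is integral. We give it the measure $dH$ that is Lebesgue measure in each $\Re H_{ij}$ with $i\le j$, and $m^{-1}$ times counting measure in each $\Im H_{ij}$ with $i<j$. For $H>0$, put
\begin{equation}\label{eqn:Wishart}
\omega_d(H)\coloneqq\kappa_d(\det H)^{g-d},\qquad\kappa_d\coloneqq\pi^{-\binom d2}\prod_{i=1}^{d}\frac{g!}{(g-i)!}\asymp g^{d(d+1)/2}.
\end{equation}
We set $\omega_d(H)=0$ for other Hermitian $H$, and $\omega_0=1$. Let $\sigma_d$ be the measure $\omega_d(H)\,dH$ on $\cH_d$. It is invariant under $H\mapsto\gamma^TH\gamma$ for $\gamma\in\GL_d(\bZ)$.

By the complex Wishart formula \cite{Goo63}, the map $V\mapsto H_{\ii I}(V)$ pushes Lebesgue measure on real $2g\times d$ matrices forward to $\omega_d$ times Lebesgue measure on all Hermitian matrices.

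\begin{lemma}\label{lem:MeanValue}
There is a function $\rho$ on $\cH_d$, depending only on $\Im H$, such that $1-O(4^{-g})\le\rho\le1$ and
$$
\bE\sum_{V\text{ primitive}}\phi(H_\tau(V))=\int_{\cH_d}\phi\,\rho\,d\sigma_d
$$
for all measurable $\phi\ge0$. Here $\phi$ is extended by zero to singular matrices.
\end{lemma}

\begin{proof}
This is a case of the mean value theorem of Siegel and Weil. Fix a skew-symmetric $A$ with $mA$ integral. Let $X$ be the smooth scheme over $\bZ$ of $2g\times d$ matrices of rank $d$ with $V^TJV=mA$, equipped with the gauge form $dV/\bigwedge_{i<j}d(V^TJV)_{ij}$. By Witt's theorem, the symplectic group is transitive on the points of $X$ over every field. A stabilizer is a semidirect product of a symplectic group and a unipotent group. It is unimodular, and both it and $\Sp_{2g}$ have Tamagawa number $1$ \cite[Chapters 2 and 3]{Wei82}.

Unfolding therefore shows that the mean of a sum over $X(\bQ)$ is the integral over the adelic points of $X$. By strong approximation, the tuples with $A(V)=A$ contribute the real integral times $\rho=\prod_p\rho_p$, where $\rho_p=\#X(\bF_p)/p^{\dim X}$. By the Wishart formula, the real integral is the integral of $\phi$ against $\sigma_d$ over $\{\Im H=-A\}$.

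Count $X(\bF_p)$ one column at a time. After $i$ columns have been chosen, the next one lies in an affine space with $p^{2g-i}$ points, of which at most $p^i$ are excluded. Hence $\prod_{i=0}^{d-1}(1-p^{2i-2g})\le\rho_p\le1$, which gives the bounds on $\rho$.
\end{proof}

For a fixed primitive $V$, the matrix $H_\tau(V)$ is singular only on a null set of $\tau$. We ignore these sets from now on.

\subsection{Orbit averages}
Let $H\in\cH_d$, and let $V$ be primitive with $A(V)=-\Im H$. Let $G_V$ and $\Gamma_V$ be the stabilizers of $V$ in $G$ and $\Gamma$. The group $U(g)$ is transitive on tuples in $\bC^g$ with a given Hermitian Gram matrix. Together with Witt's theorem, this shows that $\{\tau:H_\tau(V)=H\}$ is a single $G_V$-orbit. For $\tau$ in this orbit, define
$$
\bar u(H)\coloneqq\avg_{h\in\Gamma_V\backslash G_V}u(h\tau)\in[-\infty,\infty).
$$
Should the tuples $V$ form several $\Gamma$-orbits, we also average over these orbits, with weights proportional to the volumes of $\Gamma_V\backslash G_V$. The weights depend only on $\Im H$. Since $V$ and $V\gamma$ have the same stabilizer,
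\begin{equation}\label{eqn:GLInvariance}
\bar u(\gamma^TH\gamma)=\bar u(H),\qquad\gamma\in\GL_d(\bZ).
\end{equation}

Let $\nu=\psi\,\sigma_d$ be a probability measure on $\cH_d$, and put
$$
\Theta_\nu(\tau)\coloneqq\sum_{V\text{ primitive}}(\psi/\rho)(H_\tau(V)).
$$
Lemma \ref{lem:MeanValue} and unfolding to $\Gamma_V\backslash G$ give
\begin{equation}\label{eqn:Unfold}
\bE\,\Theta_\nu=1,\qquad\bE[u\,\Theta_\nu]=\int\bar u\,d\nu.
\end{equation}

\subsection{The second moment}
Let $0\le r\le d$ and $q=2d-r$. Divide the indices of a Hermitian $q\times q$ matrix $H$ into three groups of sizes $r$, $d-r$, $d-r$. Let $H^0$ be the principal block on the first group, $H^1$ that on the first and second, and $H^2$ that on the first and third. Let $X$ be the block between the second and third groups, and let $dX$ be the corresponding factor of $dH$.

\begin{lemma}\label{lem:Independence}
If the eigenvalues of $H^1$ and $H^2$ lie in a fixed compact subset of $(0,\infty)$, then
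$$
\int\omega_q(H)\,dX=\big(1+O(g^{-4})\big)\frac{\omega_d(H^1)\,\omega_d(H^2)}{\omega_r(H^0)}.
$$
\end{lemma}

\begin{proof}
Suppose first that $dX$ is replaced by Lebesgue measure in both $\Re X$ and $\Im X$. Then the formula holds without error term, by the Wishart formula and Fubini's theorem for the three groups of vectors. It remains to compare the sum over $\Im X$, whose mesh is $1/m\asymp1/g$, with the integral.

Let $Q_1,Q_2$ be the Schur complements of $H^0$ in $H^1,H^2$. For a suitable $X_0$, put $E=Q_1^{-1/2}(X-X_0)Q_2^{-1/2}$. As a function of $X$, $\omega_q(H)$ is proportional to $\chi=\det(I-EE^*)^{g-q}$ on $\{EE^*<I\}$, extended by zero. On this set $\det(I-EE^*)\le e^{-|E|^2}$, where $|E|$ is the Hilbert--Schmidt norm. The polynomial $\det(I-EE^*)$ has gradient $O(|E|)$ and vanishes on the boundary of the set. So for fixed $N$ the function $\chi$ is of class $C^N$, and its derivatives of order $N$ are
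$$
O\big(g^{N/2}(1+\sqrt g\,|E|)^Ne^{-g|E|^2/2}\big).
$$
Since $\int\chi\asymp g^{-(d-r)^2}$, their $L^1$-norms are $O(g^{N/2}\int\chi)$. Poisson summation in $\Im X$, with $N>\max(d^2,8)$, gives a relative error $O((\sqrt g/m)^N)=O(g^{-4})$.
\end{proof}

For a primitive $d\times r$ matrix $\xi$ with $1\le r\le d$, let $\xi_*\nu$ denote the image of a measure $\nu$ under $H\mapsto\xi^TH\xi$.

\begin{proposition}\label{prop:Equi}
Fix $C\ge1$. Let $\cK\subset\cH_d$ be the set of $H$ such that
$$
C^{-1}I\le H\le CI,\qquad\det\Re H\le1.1,\qquad\det(\xi^TH\xi)\ge1\ \text{ for all primitive }\xi.
$$
There is a finite set $\Sigma$ of primitive matrices, depending only on $d$ and $C$, with the following property. If $\nu$ is a probability measure on $\cK$ and $\xi_*\nu\le g^{-4}\sigma_r$ for every $d\times r$ matrix $\xi\in\Sigma$, then
$$
\int\bar u\,d\nu=\bE u+O(g^{-2}).
$$
\end{proposition}

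\begin{proof}
We put the identity matrix in $\Sigma$, so that $\nu=\psi\sigma_d$ with $\psi\le1$. We take $\psi=0$ outside $\cK$. By \eqref{eqn:Unfold},
$$
\int\bar u\,d\nu-\bE u=\bE\big[(u-\bE u)(\Theta_\nu-1)\big].
$$
By Proposition \ref{prop:Variance}, it suffices to prove $\bE\,\Theta_\nu^2\le1+O(g^{-4})$.

Expand $\Theta_\nu(\tau)^2$ as a sum over pairs of primitive tuples $V,V'$ with Gram matrices in $\cK$. For a sublattice of $\bZ^{2g}$, let $\Delta$ denote its Gram determinant with respect to $\Re H_\tau$. Let $\langle V\rangle$ be the lattice spanned by $V$, and put
$$
\Lambda_0=\langle V\rangle\cap\langle V'\rangle,\qquad\Lambda=\langle V\rangle+\langle V'\rangle.
$$
Their ranks are $r$ and $q=2d-r$ for some $r$. Let $\bar\Lambda$ be the saturation of $\Lambda$. The lattice $\Lambda_0$ is saturated. Since $\det\Re H\ge\det H$ for positive Hermitian $H$, the definition of $\cK$ gives the first of the inequalities
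\begin{equation}\label{eqn:Submodular}
\Delta(\Lambda_0)\ge1,\qquad\Delta(\Lambda_0)\Delta(\Lambda)\le\Delta(\langle V\rangle)\Delta(\langle V'\rangle)\le1.21.
\end{equation}
The second is the usual submodularity of covolumes.

\emph{Pairs with $\Delta(\bar\Lambda)\le\frac12$.} The lattice $\bar\Lambda$ contains $q$ independent vectors of length $O(1)$. It therefore has a basis of length $O(1)$, and it contains $O(\Delta(\bar\Lambda)^{-1/2})$ vectors of length at most $\sqrt C$. So it arises from $O(\Delta(\bar\Lambda)^{-d})$ pairs. Apply Lemma \ref{lem:MeanValue} to the bases of such lattices. For each $q$, these pairs contribute at most a constant times
$$
\kappa_q\int_{\|H\|=O(1),\ \det\Re H\le1/2}(\det\Re H)^{g-q-d}\,dH\le g^{O(1)}2^{-g}.
$$

\emph{Pairs with $\Delta(\bar\Lambda)>\frac12$.} By \eqref{eqn:Submodular}, we have $\Delta(\Lambda)<4\Delta(\bar\Lambda)$. Hence $\Lambda=\bar\Lambda$ and $\Delta(\Lambda_0)\le2.42$. Nonzero vectors of $\Lambda_0$ have length at least $1$. By Minkowski's second theorem, $\Lambda_0$ has a basis $V\xi=V'\xi'$ of length $O(1)$. The primitive matrices $\xi,\xi'$ then lie in a finite set depending only on $d$ and $C$, which we include in $\Sigma$.

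For each such matrix, fix a completion $(\xi,\xi_1)\in\GL_d(\bZ)$; when $r=0$, take $\xi_1=I$. Then $(V\xi,V\xi_1,V'\xi_1')$ is a basis of $\Lambda$. It is a primitive $q$-tuple, and together with $\xi,\xi'$ it determines $V,V'$. Apply Lemma \ref{lem:MeanValue} to these $q$-tuples, and then Lemma \ref{lem:Independence}. The pairs with $r=0$ contribute at most $1+O(g^{-4})$. For $r\ge1$ and given $\xi,\xi'$, the contribution is at most a constant times
$$
\int_{\cH_r}\frac{d\,\xi_*\nu}{d\sigma_r}\,\frac{d\,\xi'_*\nu}{d\sigma_r}\,d\sigma_r\le g^{-4}.
$$
Adding these contributions proves the proposition.
\end{proof}

\section{Holomorphic disks through several cusps}\label{sect:Disks}
In this section, we attach a holomorphic disk to a tuple of lattice vectors and apply Jensen's inequality on it (Proposition \ref{prop:Disk}). From now on $d=n+1$, and indices run from $0$ to $n$.

\subsection{Pick matrices}
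Let $a=\diag(a_0,\dots,a_n)$ have distinct real entries, and let $c=\diag(c_0,\dots,c_n)$ have positive entries. The \emph{Pick matrix} of a real skew-symmetric matrix $A$ is the real symmetric matrix $P$ given by
$$
P_{ii}=\frac1{c_i},\qquad P_{ij}=\frac{A_{ij}}{a_j-a_i}\quad(i\ne j).
$$
Thus $Pa-aP=A$. Assume that $P>0$. For $w\in\bC\setminus\{a_0,\dots,a_n\}$, put
\begin{gather*}
R(w)\coloneqq(a-w)^{-1}P^{-1},\qquad K(w)\coloneqq(\Im w)\,R(w)^*PR(w),\\
B(w)\coloneqq I-AR(w)=(a-w)PR(w).
\end{gather*}
For $H>0$ with $\Im H=-A$ and $H^{-1}+K(w)>0$, define
$$
\Phi_w(H)\coloneqq B(w)\big(H^{-1}+K(w)\big)^{-1}B(w)^*,\qquad D_w(H)\coloneqq\tfrac12\log\det\big(I+K(w)H\big).
$$
For a tuple $V$ with $A(V)=A$, define
$$
M(w)\coloneqq I-\frac1mVR(w)V^TJ.
$$
This matrix is holomorphic in $w$ and commutes with $G_V$.

\begin{lemma}\label{lem:Pick}
Let $Z$ be a frame such that $H=H_Z(V)$ and $H^{-1}+K(w)$ are positive definite. Then $M(w)Z$ is a frame, and
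$$
H_{M(w)Z}(V)=\Phi_w(H),\qquad\tfrac12\log\det Y(M(w)Z)=\tfrac12\log\det Y(Z)+D_w(H).
$$
In particular, $\Phi_w$ preserves $\Im H$. If $\Im w>0$, then
\begin{equation}\label{eqn:Depth}
\frac1{\Phi_w(H)_{ii}}\ge c_i\Im\frac1{a_i-w}\qquad\text{for all }i.
\end{equation}
\end{lemma}

\begin{proof}
From $P(a-w)-(a-z)P=A+(z-w)P$ we get
$$
R(z)^T-R(w)-R(z)^TAR(w)=(z-w)R(z)^TPR(w).
$$
Multiplying out, we find
$$
M(z)^TJM(w)=J+\frac{w-z}m\,(V^TJ)^TR(z)^TPR(w)(V^TJ).
$$
Taking $z=w$ shows that $M(w)$ is complex symplectic. Taking $z=\bar w$ gives
$$
Y(M(w)Z)=Y(Z)+\Pi^*K(w)\Pi,\qquad\Pi\coloneqq m^{-1/2}V^TJZ.
$$
Since $\Pi Y(Z)^{-1}\Pi^*=H$, this matrix is positive definite and has the stated determinant. Moreover, $\Pi\,Y(M(w)Z)^{-1}\Pi^*=(H^{-1}+K(w))^{-1}$. The formula for the Gram matrix now follows from $V^TJM(w)=B(w)V^TJ$.

If $\Im w>0$, then $K(w)>0$, and
$$
\Phi_w(H)\le B(w)K(w)^{-1}B(w)^*=\frac{(a-w)P(a-\bar w)}{\Im w}.
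$$
Comparing diagonal entries gives \eqref{eqn:Depth}.
\end{proof}

So the disk $w\mapsto M(w)Z$, $\Im w>0$, reaches the cusp of the $i$-th vector at $w=a_i$.

\subsection{The configuration}\label{sect:Configuration}
Fix $n\ge1$, and put
$$
\eta\coloneqq n^{-1/2},\qquad\eps\coloneqq\sqrt{\frac{5\log g}g}.
$$
Note that $g^{-1/2}=o(\eps)$. We take
$$
a_0=0,\quad c_0=1,\qquad a_j=\eta j/n,\quad c_j=\eta\qquad(1\le j\le n).
$$
Let $H^\circ$ be the Hermitian matrix with
$$
H^\circ_{00}=1+\eps^2,\qquad H^\circ_{jj}=1+(1+\eta^2)\eps^2,\qquad H^\circ_{0j}=\eps(1-\ii a_j)\qquad(1\le j\le n),
$$
and $H^\circ_{ij}=0$ for $1\le i<j\le n$. Let $\cB\subset\cH_{n+1}$ be the box
$$
|(H-H^\circ)_{ii}|\le g^{-1},\qquad|\Re(H-H^\circ)_{ij}|\le g^{-1/2},\qquad|\Im(H-H^\circ)_{ij}|\le g^{-1/2}\qquad(i\neq j).
$$
Let $\nu$ be the probability measure on $\cB$ proportional to $dH$.

For $H\in\cB$, we form the Pick matrix of $A=-\Im H$. It satisfies
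$$
P_{0j}=\eps+o(\eps),\qquad P_{ij}=o(\eps)\qquad(i,j\ge1,\ i\ne j).
$$
In particular, $P>0$ and $P^{-1}=c+O(\eps)$.

\begin{lemma}\label{lem:Trace}
For $H\in\cB$, we have $\tr(P^{-1}H)=\tr c+(2+\eta+o(1))\,\eps^2$.
\end{lemma}

\begin{proof}
Write $P=c^{-1}+P'$. Then $P^{-1}=c-cP'c+cP'cP'c+O(\eps^3)$, so
$$
\tr(P^{-1}H)=\sum_ic_iH_{ii}-2\sum_{i<j}c_ic_jP_{ij}\Re H_{ij}+\sum_{i<j}c_ic_j(c_i+c_j)P_{ij}^2+O(\eps^3).
$$
Up to $o(\eps^2)$, the three terms are
$$
\tr c+\big(1+n\eta(1+\eta^2)\big)\eps^2,\qquad-2n\eta\,\eps^2,\qquad n\eta(1+\eta)\,\eps^2.
$$
The coefficients of $\eps^2$ add up to $1+n\eta^2+n\eta^3=2+\eta$.
\end{proof}

The excess $(2+\eta)\eps^2$ stays bounded as $n$ grows, while $\tr c=1+\sqrt n$ does not. This is the source of the gain.

We record some expansions for $H\in\cB$ and $|w|\ge2$. They follow from $A=O(\eps)$, $A_{ii}=0$ and $P^{-1}=c+O(\eps)$:
\begin{equation}\label{eqn:Expansion}
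\begin{gathered}
K(w)=\Im(-1/w)\,P^{-1}+O(|w|^{-2}),\\
B(w)=I+O(\eps/|w|),\qquad B(w)_{ii}=1+O(\eps^2/|w|).
\end{gathered}
\end{equation}

\subsection{The disk inequality}
Along the boundary of the disk $M(w)Z$, some of the vectors become too short for Proposition \ref{prop:Equi} to apply. We lengthen them by a small holomorphic perturbation. For $\Im w\ge0$, put
$$
T\coloneqq g^{3/4},\qquad w'\coloneqq-T(w+\ii),\qquad\Psi_w\coloneqq\Phi_w\circ\Phi_{w'}.
$$
Since $|w'|\ge T$ and $K(w)\ge0$, the map $\Psi_w\colon\cB\to\cH_{n+1}$ is defined for every such $w$ outside $\{a_0,\dots,a_n\}$. Let
$$
d\varpi(t)=\frac{g\,dt}{\pi(t^2+g^2)}
$$
be the harmonic measure of the upper half-plane at the point $\ii g$.

\begin{proposition}\label{prop:Disk}
Let $0<\lambda<\min\big(2,\frac{4\pi\ord(f)}{mk}\big)$. For $H\in\cB$, we have
$$
\lambda\tr c+2g\,\bar u(\Psi_{\ii g}(H))\le\tr(P^{-1}H)+2g\int_\bR\bar u(\Psi_t(H))\,d\varpi(t)+O(1/g).
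$$
\end{proposition}

\begin{proof}
Let $V$ be primitive and let $Z$ be a frame with $H_Z(V)=H$. Put $Z_w=M(w)M(w')Z$. By \eqref{eqn:u} and Lemma \ref{lem:Pick}, the function
$$
\varphi(w)\coloneqq u(Z_w)-D_{w'}(H)-D_w(\Phi_{w'}(H))+\frac\lambda2\sum_ic_i\Im\frac1{a_i-w}
$$
differs from $\frac1k\log|\tilde f(Z_w)|$ by a harmonic function. So $\varphi$ is subharmonic or identically $-\infty$ on $\Im w>0$. It extends continuously, with values in $[-\infty,\infty)$, to real $w\ne a_i$.

We claim that $\varphi$ is bounded above. The term $D_{w'}(H)$ is bounded, and $D_w(\Phi_{w'}(H))\ge0$. In the sum, all terms are bounded except the one for the point $a_i$ nearest to $w$. That term plus $u(Z_w)$ is at most $C_{f,\lambda}$, by Lemma \ref{lem:Cusp} and \eqref{eqn:Depth}. This proves the claim, and it follows that
\begin{equation}\label{eqn:Jensen}
\varphi(\ii g)\le\int_\bR\varphi(t)\,d\varpi(t).
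\end{equation}

We now evaluate the terms of \eqref{eqn:Jensen}. For real $w$, both $D_w$ and the sum vanish. At $w=\ii g$, the expansions \eqref{eqn:Expansion} give
$$
D_w(\Phi_{w'}(H))=\frac{\tr(P^{-1}H)}{2g}+O(g^{-2}),\qquad\sum_ic_i\Im\frac1{a_i-w}=\frac{\tr c}g+O(g^{-3}).
$$
For all $w$ with $\Im w\ge0$, they give
$$
D_{w'}(H)=\frac{\tr(P^{-1}H)}2\,\Im\frac1{T(w+\ii)}+O\big(T^{-2}|w+\ii|^{-2}\big).
$$
The main term here is bounded and harmonic, so it cancels in \eqref{eqn:Jensen}. The error term contributes $O(T^{-2}g^{-1})=O(g^{-5/2})$. Multiplying \eqref{eqn:Jensen} by $2g$, we get
$$
\lambda\tr c+2g\,u(Z_{\ii g})\le\tr(P^{-1}H)+2g\int_\bR u(Z_t)\,d\varpi(t)+O(1/g).
$$
The map $Z\mapsto Z_w$ commutes with $G_V$, and $H_{Z_w}(V)=\Psi_w(H)$. Averaging as in the definition of $\bar u$ proves the proposition.
\end{proof}

\begin{remark}\label{rem:Pointwise}
This remark is not used below. Let $Z$ be a maximum point of $u$, and let $V$ be a primitive tuple with $H=H_Z(V)>0$ and $P>0$. Apply the same argument to $M(w)Z$, and let the evaluation point tend to $\ii\infty$. This gives $\lambda\tr c\le\tr(P^{-1}H)$. For a single shortest vector it yields $4\pi/s_g\le\gamma_{2g}$.
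\end{remark}

\section{Asymptotics of the slope}\label{sect:Proof}
In this section, we show that the values of $\bar u$ in Proposition \ref{prop:Disk} cancel after integration over $\cB$. We then deduce the main theorem.

\subsection{Equidistribution along the disk}
Write a positive definite Hermitian matrix as $H=L\diag(p_0,\dots,p_n)L^*$ with $L$ lower unitriangular. We call the numbers $p_i$ the \emph{pivots} of $H$.

\begin{lemma}\label{lem:Pivots}
For every integer matrix $\xi$ with $r$ independent columns, $\det(\xi^TH\xi)\ge(\min_ip_i)^r$.
\end{lemma}

\begin{proof}
After unimodular column operations, the last nonzero entries of the columns of $\xi$ lie in distinct rows. The corresponding minor of $L^*\xi$ is a nonzero integer. Now apply the Cauchy--Binet formula.
\end{proof}

\begin{proposition}\label{prop:Boundary}
Uniformly for $w=\ii g$ and for real $w\notin\{a_0,\dots,a_n\}$, we have
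$$
\int_\cB\bar u(\Psi_w(H))\,d\nu(H)=\bE u+O(g^{-2}).
$$
\end{proposition}

\begin{proof}
We verify the hypotheses of Proposition \ref{prop:Equi}. A \emph{slice} of $\cB$ is a subset on which $A=-\Im H$ is fixed. On a slice, the matrices $P$, $B(w)$ and $K(w)$ are constant.

For real $t$, put $\delta_t=1/(T(1+t^2))$. By \eqref{eqn:Expansion}, and since $K(t)=0$,
\begin{equation}\label{eqn:Raise}
\Phi_{t'}(H)=H+\delta_t\,c+o(1/g),\qquad\Psi_t(H)=B(t)\,\Phi_{t'}(H)\,B(t)^T.
\end{equation}
The error term in the first formula is in fact $O(\eps/T+T^{-2})$.

\smallskip
\emph{Case 1: $w=\ii g$, or $w=t$ is real with $|t|\ge g^{1/10}$.} Put $\tilde H=\Psi_w(H)$. By \eqref{eqn:Expansion} and \eqref{eqn:Raise}, we have
$$
\tilde H_{ij}=H^\circ_{ij}+O(g^{-1/2})\quad(i\ne j),\qquad H^\circ_{ii}-O(g^{-1})\le\tilde H_{ii}\le1+O(g^{-0.95}).
$$
For a nonempty set $S$ of indices, the principal block $\tilde H_S$ therefore satisfies
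$$
\log\det\tilde H_S=\sum_{i\in S}(\tilde H_{ii}-1)-\sum_{\substack{i,j\in S\\ i<j}}|\tilde H_{ij}|^2+o(1/g).
$$
If $0\notin S$, the second sum is $O(1/g)$. If $0\in S$, each $j\in S\setminus\{0\}$ contributes at least $(\eta^2-a_j^2-o(1))\eps^2$ to the difference of the two sums, and $a_j\le\eta$. In both cases
\begin{equation}\label{eqn:Minors}
\log\det\tilde H_S\ge(1-o(1))\,\eps^2,\qquad\text{so}\qquad(\det\tilde H_S)^{g-|S|}\ge g^{5-o(1)}.
\end{equation}

Next we bound densities. By \eqref{eqn:Expansion}, $\Psi_w-\mathrm{id}$ has Lipschitz constant $o(g^{-1/2})$ on each slice. A slice has diameter $O(g^{-1/2})$. So on a slice $\Psi_w$ is injective, has Jacobian $1+o(1)$, and differs from a translation by $o(1/g)$. Given $A$, the law of $\Re\tilde H$ is thus bounded by a constant times the uniform law on a box with sides $\asymp g^{-1}$ on the diagonal and $\asymp g^{-1/2}$ off it. The law of $\Im\tilde H$ is that of $\Im H$. It follows that, for $r=|S|$, the law of $\tilde H_S$ has density $O(g^{r(r+1)/2})=O(\kappa_r)$ with respect to $dH$. By \eqref{eqn:Wishart} and \eqref{eqn:Minors}, this law is at most $g^{-4}\sigma_r$.

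Now let $\xi$ be primitive of rank $r$. If $\det(\xi^T\xi)=1$, then $\xi$ spans a coordinate sublattice, by the Cauchy--Binet formula. So $\xi^T\tilde H\xi$ is $\GL_r(\bZ)$-equivalent to some $\tilde H_S$, and the bounds above apply. Otherwise $\det(\xi^T\xi)\ge2$, and $\det(\xi^T\tilde H\xi)\ge\frac32$ because $\tilde H=I+o(1)$. For $\xi$ in a fixed finite set, the law of $\xi^T\tilde H\xi$ has density at most $g^{O(1)}$ with respect to $dH$, so it is again at most $g^{-4}\sigma_r$. Thus Proposition \ref{prop:Equi} applies, with $C=2$, to the law of $\tilde H$.

\smallskip
\emph{Case 2: $w=t$ is real with $|t|<g^{1/10}$.} Here we prove the estimate for the uniform probability measure on each slice. Let $a_i$ be a nearest point to $t$ among $a_0,\dots,a_n$, and let $e_0,\dots,e_n$ be the standard basis. Put
$$
N\coloneqq I-\frac{c_i}{a_i-t}Ae_ie_i^T,\qquad B_0\coloneqq N^{-1}B(t).
$$
Since $(Ae_ie_i^T)^2=0$, the two expressions for $B(t)$ give
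$$
B_0=I-\sum_{j\ne i}\frac1{a_j-t}\,A(e_j-c_iP_{ij}e_i)\,e_j^TP^{-1}.
$$
Hence $B_0=I+O(\eps)$, with diagonal entries $1+O(\eps^2)$, uniformly in $t$.

By \eqref{eqn:Raise}, the matrix $H_1=B_0\Phi_{t'}(H)B_0^T$ has off-diagonal entries $O(\eps)$ and diagonal entries $1+\delta_tc_j+O(\eps^2)$. Order the indices so that $i$ comes first. Since $\delta_t\ge\frac12g^{-0.95}$, every pivot of $H_1$ is at least $1+g^{-0.96}$.

Rounding the entries of the $i$-th column of $N$ to integers, we write $N=\gamma N_0$. Here $\gamma\in\GL_{n+1}(\bZ)$, and $N_0$ is lower unitriangular with off-diagonal entries of modulus at most $\frac12$. Put $\tilde H=N_0H_1N_0^T$. Then $\Psi_t(H)=\gamma\tilde H\gamma^T$, so $\bar u(\Psi_t(H))=\bar u(\tilde H)$ by \eqref{eqn:GLInvariance}.

The eigenvalues of $\tilde H$ lie in $[C^{-1},C]$ for some $C$ depending only on $n$, and $\det\Re\tilde H=\det\Re H_1=1+o(1)$. The pivots of $\tilde H$ are those of $H_1$. By Lemma \ref{lem:Pivots},
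$$
\det(\xi^T\tilde H\xi)\ge1+g^{-0.96}\qquad\text{for all primitive }\xi.
$$
So $\tilde H\in\cK$, and $\omega_r(\xi^T\tilde H\xi)\ge\exp(g^{0.03})$ when $\xi$ has rank $r$. On the slice, the map $H\mapsto\tilde H$ is bi-Lipschitz with constants $O(1)$. For $\xi$ in a fixed finite set, the law of $\xi^T\tilde H\xi$ therefore has density at most $g^{O(1)}$ with respect to $dH$, so it is at most $g^{-4}\sigma_r$. Proposition \ref{prop:Equi} applies to each slice, and averaging over the slices completes the proof.
\end{proof}

\subsection{Sharpness of the dimension count}

\begin{theorem}\label{thm:Final}
For every $\delta>0$ and all sufficiently large $g$, we have $1\le\mu_g(1/s_g)\le g^\delta$. Consequently,
$$
\frac{4\pi^2e}{s_g}=g+\frac12\log g+o(\log g).
$$
\end{theorem}

\begin{proof}
Fix $n\ge1$, and let $\eta$, $\eps$, $\nu$ be as in Section \ref{sect:Configuration}. Let $f$ be any nonzero cusp form, and let $\lambda$ be as in Proposition \ref{prop:Disk}. Integrate the inequality of that proposition against $\nu$. Since $\bar u$ is bounded above, we may exchange the integrals over $\cB$ and $\bR$. By Proposition \ref{prop:Boundary}, the two terms involving $\bar u$ both become $2g\,\bE u+O(1/g)$. Here $\bE u$ is finite by Proposition \ref{prop:Variance}. Lemma \ref{lem:Trace} then gives
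$$
(\lambda-1)\tr c\le(2+\eta+o(1))\,\eps^2.
$$
Since $\tr c=1+1/\eta$ and $\eps^2=5(\log g)/g$, we obtain
$$
\lambda\le1+(10\eta+o(1))\frac{\log g}g.
$$
The right-hand side is independent of $f$ and $\lambda$, and it is less than $2$ for large $g$. It therefore bounds $4\pi/(ms_g)$. As $(\pi m)^g=g!$, we conclude that
$$
\mu_g(1/s_g)=\frac1{2\zeta(2g)}\Big(\frac{4\pi}{ms_g}\Big)^g\le g^{10\eta+o(1)}.
$$
Choosing $n>100/\delta^2$ proves the upper bound. The lower bound is \eqref{eqn:Tai}.

Finally, Stirling's formula gives $e\,(g!)^{1/g}=g+\frac12\log(2\pi g)+o(1)$. Hence
$$
\frac{4\pi^2e}{s_g}=e\,(g!)^{1/g}\big(2\zeta(2g)\,\mu_g(1/s_g)\big)^{1/g}=g+\frac12\log g+o(\log g).
$$
\end{proof}

\end{document}
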